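\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm,times}
\usepackage[colorlinks]{hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{definition}[lemma]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ac}{\mathcal{A}}
\newcommand{\Bc}{\mathcal{B}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Dc}{\mathcal{D}}
\newcommand{\Ec}{\mathcal{E}}
\newcommand{\Kc}{\mathcal{K}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\Mc}{\mathcal{M}}
\newcommand{\Nc}{\mathcal{N}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\Rc}{\mathcal{R}}
\newcommand{\Tc}{\mathcal{T}}
\newcommand{\Vc}{\mathcal{V}}
\newcommand{\Zc}{\mathcal{Z}}
\newcommand{\Sg}{\mathfrak{S}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\sV}{\mathsf{V}}
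\newcommand{\sE}{\mathsf{E}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\sQ}{\mathsf{Q}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\jp}[1]{\langle #1\rangle}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\title{An almost global existence theorem for symmetric gravity water waves on the $d$-dimensional torus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove an almost global existence theorem for the water waves equations with gravity and without surface tension, over a flat bottom at a typical depth $h$. The horizontal variable runs over a circle or over a typical flat torus of any dimension $d$, and the data are even. The result also covers a three dimensional fluid in a typical rectangular tank. If the initial datum is analytic in a strip of width $\sigma$ and has a sufficiently small size $\eps$ there, then the solution exists and keeps a size of order $\eps$ up to the time $\eps^{-r}$. The exponent $r$ is arbitrary, provided $\sigma\geq C_d\,rh$. No non resonance condition is imposed on the datum.
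\end{abstract}

\tableofcontents

\section{Introduction and statements}

The subject of this paper is the system of pure gravity water waves
\begin{equation}\label{ww}
\partial_t\eta=G(\eta)\psi,\qquad
\partial_t\psi=-\eta-\frac12|\nabla\psi|^2+\frac{(G(\eta)\psi+\nabla\eta\cdot\nabla\psi)^2}{2(1+|\nabla\eta|^2)},\qquad x\in\T,
\end{equation}
where $\T$ is a flat torus of dimension $d\geq1$. The fluid fills the region $-h<x_{d+1}<\eta(t,x)$, where $h>0$ and $\eta$ has zero mean. Its velocity potential $\Phi$ is harmonic, equals $\psi$ on the surface and has zero normal derivative on the bottom. The Dirichlet--Neumann operator is $G(\eta)\psi=(\partial_{d+1}\Phi-\nabla\eta\cdot\nabla_x\Phi)|_{x_{d+1}=\eta}$. The linear frequencies at rest are
$$
\omega_k=\sqrt{|k|\tanh(h|k|)}.
$$
Waves on a torus do not disperse, and the lifespan of a solution of size $\eps$ depends on the resonances between these numbers. One speaks of almost global existence when the time $\eps^{-r}$ is reached for every $r$, the required regularity of the data being allowed to grow with $r$.

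Two results for $d=1$ and even data are close to ours. Berti \& Delort \cite{BD} proved almost global existence in Sobolev spaces \emph{in the presence of surface tension}, for almost all values of the parameters (see \cite{BMM} for data without symmetry). Baldi, Berti, Haus \& Montalto \cite{BBHM} treated \eqref{ww} itself and constructed, for most depths, small standing waves which are quasi-periodic in time. The first result concerns all small data, but uses capillarity both to move the frequencies and to make dispersion stronger than transport. The second needs no capillarity, but concerns particular solutions. Almost global existence for pure gravity waves has remained open. We prove it here for symmetric analytic data, for almost every depth and in every dimension.

\medskip

Let us describe the framework. Let $\Zc\subset\R^d$ be the lattice of wave vectors of $\T$ and let $\Sg$ be the finite group of linear isometries preserving $\Zc$. A function on $\T$ is called \emph{symmetric} if it is invariant under $\Sg$. With $\jp{k}=1+|k|$, we assume that for some $\gamma,\tau>0$
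\begin{equation}\label{dioph}
\big||j|-|k|\big|\geq\gamma\jp{k}^{-\tau}\qquad\text{for all }j,k\in\Zc\text{ with }j\notin\Sg k .
\end{equation}
This holds in the following three cases.
\begin{enumerate}
\item[(a)] $\T$ is any circle. Symmetric then means even.
\item[(b)] $\T$ is almost any flat torus. Symmetric then means $f(-x)=f(x)$.
\item[(c)] $\T=\prod_i\R/2\pi L_i\Z$ for almost any $(L_1,\dots,L_d)$. Symmetric then means even in each variable. By reflection (see \cite{ABZ16}), such solutions describe the fluid in a tank with vertical walls and base $\prod_i[0,\pi L_i]$.
\end{enumerate}
Indeed, for $j\notin\Sg k$ the number $|j|^2-|k|^2$ is a non trivial integer combination of the independent entries of a Gram matrix of $\Zc$ in case (b), and of the $L_i^{-2}$ in case (c). It suffices that these numbers form a Diophantine vector.

For $\rho\geq0$ and $s\in\R$, let $\Lc_{\rho,s}$ be the space of functions $f=\sum_{k\in\Zc}\hat f_ke^{ik\cdot x}$ such that
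$$
|f|_{\rho,s}=\sum_{k\in\Zc}\jp{k}^se^{\rho|k|}|\hat f_k|<\infty .
$$
We write $\Lambda$ for the Fourier multiplier with symbol $\omega_k$. Our result is the following.

\begin{theorem}\label{main}
There is a constant $C_d$ depending only on $d$ and, for each torus satisfying \eqref{dioph}, a set $\Vc\subset(0,\infty)$ of full measure with the following property. Let $h\in\Vc$, let $r,s\geq1$ be integers and let $\sigma\geq C_d\,rs\,h$. There are $C,\eps_0>0$ such that, if $\eta_0,\psi_0$ are real symmetric functions of zero mean with
$$
|\eta_0|_{\sigma,0}+|\nabla\psi_0|_{\sigma,0}\leq\eps\leq\eps_0,
$$
then \eqref{ww} has a solution with datum $(\eta_0,\psi_0)$ on $|t|\leq\eps^{-r}$. It is $C^1$ in $t$, analytic in $x$, and
\begin{equation}\label{est1}
|\eta(t)|_{0,s}+|\nabla\psi(t)|_{0,s}\leq C\eps\qquad\text{for }|t|\leq\eps^{-r}.
\end{equation}
Moreover the function $u=\Lambda^{-1/2}\eta+i\Lambda^{1/2}\psi$ satisfies
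\begin{equation}\label{est2}
\sum_{k\in\Zc}\jp{k}^s\big||\hat u_k(t)|-|\hat u_k(0)|\big|\leq\eps^{3/2}\qquad\text{for }|t|\leq\eps^{-r}.
\end{equation}
\end{theorem}

The exponent of the lifespan thus grows linearly with $\sigma/h$, and by \eqref{est2} the linear modes exchange almost no energy during this time. If the datum is $\eps$ times a fixed symmetric entire function, for instance a trigonometric polynomial, the lifespan exceeds every power of $1/\eps$ as $\eps\to0$.

Without surface tension, cubic energy estimates give the time $\eps^{-2}$: see \cite{HIT} for $d=1$ in finite depth and \cite{Zh} for $d=2$ in infinite depth. For $d=1$ in infinite depth, Berti, Feola \& Pusateri \cite{BFP} reached $\eps^{-3}$ (see also \cite{Wu}). In that same setting He, Xiao \& Cao \cite{HXC} recently obtained $\eps^{-5}$ under a non resonance condition on the datum, and arbitrary powers on some open sets around special profiles. The analytic Cauchy theory of \cite{ABZ22} gives $\eps^{-1}$. For $d=2$ with surface tension we refer to \cite{IP,FMM}, and for a survey to \cite{Ber}. As far as we know, for pure gravity waves and a whole ball of periodic data, even symmetric and analytic ones, the literature contains no lifespan beyond $\eps^{-3}$ for $d=1$, and none beyond $\eps^{-2}$ for $d=2$.

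There are two obstacles. First, the depth moves the high frequencies only by exponentially small amounts, so that some divisors are exponentially small for every $h$:
\begin{equation}\label{example}
\omega_{4k}-2\omega_k\sim2|k|^{1/2}e^{-2h|k|}\qquad\text{as }|k|\to\infty .
\end{equation}
Second, the nonlinearity contains a transport term of order $1$, whereas the linear part has order $1/2$. In the presence of vorticity, energy can in fact be transferred to high frequencies \cite{LMMT}. The proof rests on three ideas.

\begin{itemize}
\item The starting point is taken from the work of Faou \& Gr\'ebert \cite{FG} on the Schr\"odinger equation. In $\ell^1$ norms, conservation of momentum carries exponential weights through polynomial expansions at no cost. One can therefore cut at a frequency $N$ which is only logarithmic in $\eps$, and no non resonance condition is needed for exchanges among the modes above $N$. For us the tail has size $e^{-\sigma N}$ and the divisors have size $e^{-2hN}$, which explains the ratio $\sigma/h$. This gives a quasi-periodic approximate solution through every datum.

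\item The semilinear estimate of the tail in \cite{FG} has no analogue for \eqref{ww}. We replace it by an almost conserved quadratic form for the linearized system. As in the theory of standing waves \cite{PT,BBHM}, we remove the transport term by following the surface particles, and we decouple positive from negative frequencies. We do not reduce the high modes any further, since only their total action is needed. The low modes are controlled by their symplectic products with the derivatives of the family of approximate solutions, a device familiar in KAM theory \cite{LGJV}.

\item The exact solution is obtained by Newton's method in a strip which shrinks with time, as in Nirenberg's proof of the Cauchy--Kowalevski theorem \cite{Nir}. The point is to take this strip \emph{very thin}, of width $T^{-12}$ for a time $T$. The analytic weight then almost commutes with the operator of order $1/2$, and the shrinking still absorbs the remaining terms of order $1$. No pseudo-differential calculus is needed, and the dimension plays no role.
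\end{itemize}

We make no claim about Sobolev data, infinite depth, or arbitrary $r$ for a fixed ratio $\sigma/h$. Symmetry serves to make the linear frequencies simple. Without it the modes $k$ and $-k$ are resonant, and our construction of the approximate solution does not apply.

\section{Setting and hypotheses}

Throughout, the first component of an unknown has zero mean. The second is a potential: it is taken modulo constants and identified with its representative of zero mean. A solution of \eqref{ww} modulo constants becomes a true solution after adding a function of time to $\psi$. On functions of zero mean we use the norms $\|w\|_{H^p}=\||D|^pw\|$, where $\|\cdot\|$ is the $L^2$ norm for the normalized measure.

\subsection{Functions and operators}

For $\rho,s\geq0$ we have $|fg|_{\rho,s}\leq|f|_{\rho,s}|g|_{\rho,s}$. Derivatives can be traded for analyticity:
\begin{equation}\label{loss}
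|f|_{\rho',s+p}\leq C_p(\rho-\rho')^{-p}|f|_{\rho,s}\qquad\text{for }0<\rho-\rho'\leq1,\ p\geq0.
\end{equation}
If $\beta$ takes values in $\C^d$, then $|e^{ik\cdot\beta}|_{\rho,s}\leq e^{|k||\beta|_{\rho,s}}$. Summing the Fourier series of $f$ gives
\begin{equation}\label{compo}
|f\circ(\id+\beta)|_{\rho,s}\leq|f|_{2\rho,s}\qquad\text{if }|\beta|_{\rho,s}<\rho,
\end{equation}
and shows that the composition is holomorphic in $(f,\beta)$.

An operator $A$ acting on functions on $\T$, possibly Hilbert space valued, has a matrix $(A_{jk})$ in the Fourier basis. We say that $A\in\Mc_{\rho,s}$ if
$$
\|A\|_{\rho,s}=\sum_{m\in\Zc}\jp{m}^se^{\rho|m|}\sup_k\|A_{k+m,k}\|<\infty,
$$
and we set $A^\rho=e^{\rho|D|}Ae^{-\rho|D|}$. Multiplication by $f$ has norm $|f|_{\rho,s}$. The norm of a Fourier multiplier is the supremum of its symbol.

\begin{lemma}\label{op}
Let $\rho,s\geq0$. The norm $\|\cdot\|_{\rho,s}$ is submultiplicative and invariant under adjunction. For $|p|\leq s$, the norms of $A$ on $\Lc_{\rho,p}$ and of $A^\rho$ on $H^p$ are at most $C\|A\|_{\rho,s}$. Finally
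\begin{equation}\label{comm}
\|A^\rho-A\|_{0,s}\leq\rho\|A\|_{\rho,s+1},\qquad
\|\Lambda^{\pm1/2}A\Lambda^{\mp1/2}\|_{\rho,s}\leq C\|A\|_{\rho,s+1},
\end{equation}
the last bound being on functions of zero mean. The constants do not depend on $\rho$.
\end{lemma}

\begin{proof}
Decompose $A$ into its diagonals and use $\jp{j}\leq\jp{k}\jp{j-k}$ and $||j|-|k||\leq|j-k|$. For \eqref{comm}, use also $|e^x-1|\leq|x|e^{|x|}$ and the fact that $\omega_k$ is comparable to $\jp{k}^{1/2}$ for $k\neq0$.
\end{proof}

\subsection{Nonlinearity in moving coordinates}

We write \eqref{ww} as $\partial_t(\eta,\psi)=F_0(\eta,\psi)$. The vertical and horizontal velocities at the surface are
$$
B=\frac{G(\eta)\psi+\nabla\eta\cdot\nabla\psi}{1+|\nabla\eta|^2},\qquad V=\nabla\psi-B\nabla\eta .
$$
Let $X=\id+\beta$ be a diffeomorphism of $\T$ close to the identity and let $J=\det DX$. We set
$$
U=(U_1,U_2)=X^\sharp(\eta,\psi):=(J\,\eta\circ X,\ \psi\circ X),\qquad \sB=B\circ X,\qquad\sV=V\circ X .
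$$
Suppose that $\beta$ depends on time and put $\xi=(DX)^{-1}\partial_t\beta$. The chain rule and Piola's identity $J(\dv g)\circ X=\dv(J(DX)^{-1}g\circ X)$ give, for any time dependent $(\eta,\psi)$,
\begin{equation}\label{conj}
\partial_tU-F(U)=X^\sharp\big(\partial_t(\eta,\psi)-F_0(\eta,\psi)\big),
\end{equation}
where
$$
F(U)=F(\beta,\partial_t\beta,U):=X^\sharp F_0(\eta,\psi)+\big(\dv(U_1\xi),\ \xi\cdot\nabla U_2\big).
$$

\begin{proposition}\label{hol}
We have $J\,(G(\eta)\psi)\circ X=\Lambda\Kc\Lambda U_2$, where $\Kc=\Kc(\beta,U_1)$ is a real self-adjoint operator and $\Kc(0,0)=I$. For $\rho,s\geq0$:
\begin{enumerate}
\item[(i)] $\Kc$ extends to a bounded holomorphic map from a ball of $\Lc_{\rho,s+2}$ to $\Mc_{\rho,s}$;
\item[(ii)] $F$, $\sB$, $\sV$, $J^{\pm1}$ and $(DX)^{-1}$ extend to bounded holomorphic functions of $(\beta,\partial_t\beta,U)$, from a ball of $\Lc_{\rho,s+3}$ to $\Lc_{\rho,s}$.
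\end{enumerate}
The balls are centered at the origin. Their radii and the bounds do not depend on $\rho$.
\end{proposition}

\begin{proof}
The map
$$
\Xi(y,y_{d+1})=\big(X(y),\ y_{d+1}+(1+y_{d+1}/h)\,U_1(y)/J(y)\big)
$$
sends the strip $\T\times(-h,0)$ onto the fluid domain. Define a symmetric matrix $\sQ$ by $I+\sQ=\det(D\Xi)(D\Xi)^{-1}(D\Xi)^{-T}$.

In the space of $L^2$ vector fields on the strip, let $\sP$ be the orthogonal projection onto the gradients of $H^1$ functions vanishing at the top. Let $\sE f$ be the gradient of the harmonic extension of $f$ to the strip, with Neumann condition at the bottom. Then $\sP\sE=0$ and $\sE^*\sE=\Lambda^2$. Both $\sP$ and $\sE\Lambda^{-1}$ commute with horizontal translations, so they are operator valued Fourier multipliers of norm $1$.

Let $g=\nabla(\Phi\circ\Xi)$. Then $g-\sE U_2$ lies in the range of $\sP$, and the weak form of Laplace's equation is $\sP(I+\sQ)g=0$. Hence $(I+\sP\sQ)g=\sE U_2$. Green's formula gives $J(G(\eta)\psi)\circ X=\sE^*(I+\sQ)g$, and $\sE^*g=\Lambda^2U_2$. This proves the announced identity with
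$$
\Kc=I+\sum_{p\geq0}(-1)^p\,(\sE\Lambda^{-1})^*\,\sQ(\sP\sQ)^p\,\sE\Lambda^{-1}.
$$
Each term is real and self-adjoint. The matrix $\sQ$ is a rational function of $D\Xi-I$ which vanishes at $0$. The entries of $D\Xi-I$ are affine in $y_{d+1}$, with coefficients given by $D\beta$, $U_1/J$ and $\nabla(U_1/J)$. Multiplication by $\sQ$ is therefore holomorphic, with $\|\sQ\|_{\rho,s}\leq1/2$, on a ball of $\Lc_{\rho,s+2}$ whose radius does not depend on $\rho$. This gives (i).

By (i) with $s+1$ in place of $s$, the function $\Lambda\Kc\Lambda U_2$ is holomorphic from $\Lc_{\rho,s+3}$ to $\Lc_{\rho,s}$. Since $(\nabla f)\circ X=(DX)^{-T}\nabla(f\circ X)$, (ii) follows from the algebra property.
\end{proof}

\subsection{Linearized system}

To a variation $\delta=(\delta_1,\delta_2)$ of $U$ we associate Alinhac's good unknown and its complex form:
$$
\zeta=\delta_1,\quad\varphi=\delta_2-\sB\delta_1/J,\qquad
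\Cc_U\delta=\big(\Lambda^{-1/2}\zeta+i\Lambda^{1/2}\varphi,\ \Lambda^{-1/2}\zeta-i\Lambda^{1/2}\varphi\big).
$$
We write $\Cc_0$ for this map when $\beta=0$ and $U=0$. We also set
\begin{equation}\label{coef}
\begin{gathered}
v=(DX)^{-1}(\sV-\partial_t\beta),\qquad a=\frac{1+\partial_t\sB+v\cdot\nabla\sB}{J},\\
S=\frac12\begin{pmatrix}a+\Kc&a-\Kc\\a-\Kc&a+\Kc\end{pmatrix},\qquad
\Sigma=\begin{pmatrix}1&0\\0&-1\end{pmatrix}.
\end{gathered}
\end{equation}
Here multiplication by $a$ is followed by removal of the mean, so $S$ is self-adjoint.

\begin{lemma}\label{lin}
Let $\beta$ and $U$ be real, small, smooth in space and $C^1$ in time ($U$ need not be a solution). The equation $\partial_t\delta-\dd F(U)\delta=f$ is equivalent to the following equation for $W=\Cc_U\delta$:
\begin{equation}\label{eqW}
\partial_tW=-i\Sigma\Lambda^{1/2}S\Lambda^{1/2}W-\Tc_vW+\Cc_Uf .
\end{equation}
The operator $\Tc_v$ satisfies $\|\Tc_v^\rho\|_{H^{1/2}\to H^{-1/2}}\leq C|v|_{\rho,1}$ for all $\rho\geq0$.
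\end{lemma}

\begin{proof}
Assume first that $\beta=0$. By Lannes' formula \cite[Theorem 3.21]{Lan}, the derivative of $G(\eta)\psi$ in the direction $\delta$ is
$$
G'=G(\eta)\varphi-\dv(V\zeta).
$$
On the torus as in $\R^d$, this comes from differentiating $G(\eta)\psi=-\dv\int_{-h}^\eta\nabla_x\Phi\,\dd x_{d+1}$, the derivative of $\Phi$ being the harmonic extension of $\varphi$. The derivative of the second component of $F_0$ is $-\zeta-V\cdot\nabla\delta_2+BG'+BV\cdot\nabla\zeta$. We subtract $B$ times the first linearized equation from the second and obtain
\begin{equation}\label{good}
\partial_t\zeta+\dv(v\zeta)-\Lambda\Kc\Lambda\varphi=f_1,\qquad
\partial_t\varphi+v\cdot\nabla\varphi+a\zeta=f_2-\sB f_1/J,
\end{equation}
with $v=V$ and $J=1$.

For general $\beta$, we linearize \eqref{conj} with $\beta$ fixed and apply $X^\sharp$ to this system. The operator $\partial_t+V\cdot\nabla$ on functions becomes $\partial_t+v\cdot\nabla$, and $\partial_t+\dv(V\,\cdot)$ on densities becomes $\partial_t+\dv(v\,\cdot)$. So \eqref{good} still holds.

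In terms of $W$, \eqref{good} is \eqref{eqW}, where $\Tc_v$ is conjugate by a constant matrix to the diagonal operator with entries $\Lambda^{-1/2}\dv(v\Lambda^{1/2}\,\cdot)$ and $\Lambda^{1/2}v\cdot\nabla\Lambda^{-1/2}$. Its bound follows from Lemma \ref{op} on $H^{\pm1/4}$.
\end{proof}

\subsection{Non resonance condition}

Let $\Zc_+$ be a set of representatives of the non zero orbits of $\Sg$ in $\Zc$. By \eqref{dioph}, its elements have distinct lengths. For $\ell\in\Z^{\Zc_+}$ of finite support we set
$$
\Omega(\ell)=\sum_j\ell_j\omega_j,\qquad|\ell|_1=\sum_j|\ell_j|.
$$
We denote by $\mu_-(\ell)$ and $\mu_+(\ell)$ the smallest and the largest $|j|$ such that $\ell_j\neq0$. The next result is proved in the Appendix. By \eqref{example}, its exponential factor cannot be improved.

\begin{proposition}\label{nonres}
Assume \eqref{dioph}. There is a set $\Vc\subset(0,\infty)$ of full measure such that, for $h\in\Vc$ and $M\geq1$, there are $c,\nu>0$ with
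$$
|\Omega(\ell)|\geq c\,\jp{\mu_+(\ell)}^{-\nu}e^{-2h\mu_-(\ell)}\qquad\text{whenever }0<|\ell|_1\leq M .
$$
\end{proposition}

From now on $h\in\Vc$ and an integer $M$ are fixed, and $N$ is a large parameter. A mode $k$ is \emph{low} if $|k|\leq N$ and \emph{high} otherwise. We put
$$
\Gamma=e^{2hN},\qquad\text{and we write }A\lesssim A'\text{ for }A\leq CN^CA' .
$$
Constants $C$ may depend on $\T$, $h$, $\sigma$, $M$ and the Sobolev indices involved, but never on $N$ or $\eps$.

\begin{lemma}\label{div}
Let $0<|\ell|_1\leq M+2$, and assume that the non zero entries of $\ell$ at high modes all have the same sign. Then
$$
\max\{\omega_j:\ell_j\neq0\}\lesssim\Gamma\,|\Omega(\ell)| .
$$
In particular $|\Omega(\ell)|^{-1}\lesssim\Gamma$.
\end{lemma}

\begin{proof}
Call the maximum $\omega^*$. If $\ell$ has no low entry, then $|\Omega(\ell)|\geq\omega^*$. The low entries contribute at most $(M+2)\sqrt N$ to $\Omega(\ell)$, so $|\Omega(\ell)|\geq\omega^*/2$ if $\omega^*\geq2(M+2)\sqrt N$. In the remaining case $\omega^*\lesssim1$, $\mu_+(\ell)\leq CN$ and $\mu_-(\ell)\leq N$, and Proposition \ref{nonres} applies.
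\end{proof}

\subsection{Admissible polynomials}

For $j\in\Zc_+$, let $e_j$ be the sum of the $e^{ik\cdot x}$ over the orbit of $j$, normalized in $L^2$. These functions are real, because $-I\in\Sg$. They form an orthonormal basis of the symmetric functions of zero mean.

Let $n\lesssim1$ be the number of low modes in $\Zc_+$. We use variables $z=(z^+,z^-)\in\C^{2n}$ indexed by these modes, and call $z$ \emph{real} if $z^-=\overline{z^+}$. We write $|z|$ for the Hermitian norm and
$$
|z|_\rho=\sum_je^{\rho|j|}(|z_j^+|+|z_j^-|).
$$
For a multi-index $\alpha=(\alpha^+,\alpha^-)$ we set $\ell(\alpha)=\alpha^+-\alpha^-$.

\begin{definition}
A polynomial $Q(z)=\sum Q_\alpha z^\alpha$ whose coefficients are functions on $\T$ is admissible if each $Q_\alpha$ has its spectrum in $\{|k|\leq\sum_j(\alpha_j^++\alpha_j^-)|j|\}$. We set $[Q]=\max_\alpha|Q_\alpha|_{0,0}$.
\end{definition}

This is the form taken by the zero momentum condition of \cite{FG} for symmetric functions. It has the same consequence as there.

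\begin{lemma}\label{poly}
Let $Q$ be admissible and homogeneous of degree $1\leq m\leq M$. Then, uniformly in $\rho\geq0$,
$$
|Q(z)|_{\rho,s}\lesssim[Q]\,|z|_\rho^m,\qquad|\dd Q(z)z'|_{\rho,s}\lesssim[Q]\,|z|_\rho^{m-1}|z'|_\rho .
$$
\end{lemma}

\begin{proof}
We have $|Q_\alpha|_{\rho,s}\leq\jp{MN}^s[Q]\prod_je^{\rho|j|(\alpha_j^++\alpha_j^-)}$. We give one weight $e^{\rho|j|}$ to each factor of $z^\alpha$ and sum over $\alpha$.
\end{proof}

\section{Proof of the main theorem}

We assume $M\geq50r$ and $\sigma\geq10Mh$; the value of $M$ is chosen in \eqref{choiceM}. We set
\begin{equation}\label{param}
T=\eps^{-r},\qquad N=\frac{|\ln\eps|}{20h},\qquad\text{so that}\quad\Gamma=\eps^{-1/10},\quad e^{-\sigma N}\leq\eps^{M/2}.
\end{equation}
All statements below hold for $\eps$ small enough. Since $\eps\Gamma^4=\eps^{3/5}$, a bound $A\lesssim(\eps\Gamma^4)^m$ with $m\geq1$ implies $A\leq\eps^{m/2}$. System \eqref{ww} is invariant under $(t,\psi)\mapsto(-t,-\psi)$, so we only consider $0\leq t\leq T$.

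\subsection{Recursive equations}

We look for a family of approximate solutions $\Psi(z)$, together with the displacement $\beta(z)$ of their surface particles. The parameter $z$ rotates with frequencies $\varpi_j(z)$, so that the time derivative acts on functions of $z$ as
$$
\Dc=-i\sum_j\varpi_j(z)\big(z_j^+\partial_{z_j^+}-z_j^-\partial_{z_j^-}\big).
$$
An index $m$ on a polynomial denotes its homogeneous part of degree $m$. We write $\Dc_p$ for the part of $\Dc$ coming from the terms of degree $p$ of the $\varpi_j$.

\begin{proposition}\label{approx}
There are admissible polynomials $\Psi=\sum_{m=1}^M\Psi_m$ and $\beta=\sum_{m=1}^M\beta_m$, and polynomials $\varpi_j=\omega_j+\sum_{m=2}^{M-1}\varpi_{j,m}$ in the products $z_k^+z_k^-$ with real coefficients, such that:
\begin{enumerate}
\item[(i)] $\Cc_0\Psi_1(z)=(\sum z_j^+e_j,\sum z_j^-e_j)$. For real $z$, $\Psi(z)$ is real, symmetric and of zero mean, and $\beta(z)$ is real and $\Sg$-equivariant.
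\item[(ii)] The functions $R=\Dc\Psi-F_0(\Psi)$ and $\Dc\beta-V(\Psi)\circ(\id+\beta)$ are $O(|z|^{M+1})$ at $z=0$.
\item[(iii)] $[\Psi_m]\lesssim\Gamma^{m-1}$, $[\varpi_{j,m}]\lesssim\Gamma^{m-1}$ and $[\beta_m]\lesssim\Gamma^m$.
\end{enumerate}
\end{proposition}

\begin{proof}
The first component of $F_0$ is linear in $\psi$, and the second is $-\eta$ plus a quadratic form in $\psi$. In the variables $(u^+,u^-)=\Cc_0(\eta,\psi)$, the system therefore reads
$$
i\partial_tu^+=\Lambda u^++\Nc(u^+,u^-),\qquad-i\partial_tu^-=\Lambda u^-+\Nc(u^-,u^+),
$$
with $\Nc$ at least quadratic. If $u^+$ and $u^-$ are both real valued, then $\eta$ is real and $\psi$ is purely imaginary, so $\Nc(u^+,u^-)$ is real valued.

By Proposition \ref{hol} with $\beta=0$, the Taylor terms of $\Nc$ and of $V$ are bounded multilinear maps with a finite loss of derivatives. They commute with $\Sg$. They also commute with translations, so spectra add under them and admissibility is preserved. On admissible polynomials of degree at most $M$, the loss of derivatives costs only a power of $N$.

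We seek $u^+(z)=\sum u_\alpha z^\alpha$ with real valued symmetric coefficients, and put $u^-(z^+,z^-)=u^+(z^-,z^+)$. Then $\Psi=\Cc_0^{-1}(u^+,u^-)$ is real for real $z$. The exchange of $z^+$ and $z^-$ changes $\Dc$ into $-\Dc$, so it suffices to solve the first equation. In degree $m\geq2$ it is
\begin{equation}\label{rec1}
\sum_{|\alpha|=m}\big(\Omega(\ell(\alpha))-\Lambda\big)u_\alpha z^\alpha+\sum_j\varpi_{j,m-1}z_j^+e_j
=\Nc(u^+,u^-)_m-\sum_{p=2}^{m-2}i\Dc_pu^+_{m-p}.
\end{equation}
Call the right-hand side $Q_m$. By induction it is known and admissible, its coefficients are real, symmetric and of zero mean, and $[Q_m]\lesssim\Gamma^{m-2}$. Consider a term $c\,z^\alpha e_k$ of $Q_m$, and let $\mathbf 1_k$ be the unit vector of $\Z^{\Zc_+}$ at $k$.
\begin{itemize}
\item If $\ell(\alpha)=\mathbf 1_k$, then $z^\alpha=z_k^+\prod_j(z_j^+z_j^-)^{\alpha_j^-}$. We put $c\prod_j(z_j^+z_j^-)^{\alpha_j^-}$ into $\varpi_{k,m-1}$.
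\item Otherwise we put $c\,e_k/\Omega(\ell(\alpha)-\mathbf 1_k)$ into $u_\alpha$. By Lemma \ref{div}, this costs a factor $\lesssim\Gamma$.
\end{itemize}
This solves \eqref{rec1} with the stated properties.

The equation for $\beta$ in degree $m\geq1$ is
\begin{equation}\label{rec2}
-i\sum_{|\alpha|=m}\Omega(\ell(\alpha))\beta_\alpha z^\alpha=\big(V(\Psi)\circ(\id+\beta)\big)_m-\sum_{p=2}^{m-1}\Dc_p\beta_{m-p},
\end{equation}
where the composition is expanded by Taylor's formula. The right-hand side $Q'_m$ involves only $\beta_1,\dots,\beta_{m-1}$. Since $[V(\Psi)_p]\lesssim\Gamma^{p-1}$, it is by induction admissible, with $[Q'_m]\lesssim\Gamma^{m-1}$.

Assume also that $\beta_1,\dots,\beta_{m-1}$ are invariant under the exchange of $z^+$ and $z^-$. This exchange fixes $\eta$ and changes the signs of $\psi$, $V$ and $\Dc$. It therefore changes the sign of $Q'_m$, which consequently contains no monomial with $\ell(\alpha)=0$. We set $\beta_\alpha=0$ for these $\alpha$, and divide using Lemma \ref{div} for the others. The resulting $\beta_m$ is invariant under the exchange, real for real $z$ and equivariant, and $[\beta_m]\lesssim\Gamma^m$.
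\end{proof}

Let $\Oc=\{z\in\C^{2n}:|z|_0<\Gamma^{-3}\}$. On any fixed multiple of $\Oc$ we have $|z|_{2h}\leq C\Gamma^{-2}$. Hence Lemma \ref{poly} gives, for each fixed $q$,
$$
|\Psi(z)|_{2h,q}+|\beta(z)|_{2h,q}\lesssim\Gamma^{-1},\qquad|\varpi_j(z)|\lesssim1 .
$$
By Cauchy's inequality, such bounds are preserved by $\Dc$. Since $N^C\Gamma^{-1}\to0$, we can apply \eqref{compo} and Proposition \ref{hol}; only finitely many values of $q$ will be needed. We define
$$
X(z)=\id+\beta(z),\qquad U^a(z)=X(z)^\sharp\Psi(z),
$$
and let $v^a(z)$ and $S^a(z)$ be given by \eqref{coef} at $U^a$, with $\Dc$ in place of $\partial_t$. The maps
\begin{equation}\label{bounded}
R\in\Lc_{2h,q},\qquad U^a,\ \Dc U^a,\ v^a\in\Lc_{h,q},\qquad S^a\in\Mc_{h,q}
\end{equation}
are then holomorphic on $2\Oc$, with norms $\lesssim1$. Moreover $S^a(0)=I$, and $R$ and $v^a$ are $O(|z|^{M+1})$. We shall use Schwarz's lemma in the following form: if $f$ is holomorphic on $\Oc$ and $f(z)=O(|z|^m)$, then
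\begin{equation}\label{schwarz}
\|f(z)\|\leq(\Gamma^3|z|_0)^m\sup_\Oc\|f\| .
\end{equation}

Every datum is very close to the family $\Psi$. This is the only place where the width $\sigma$ has to be large.

\begin{lemma}\label{datum}
There is a real $z_0$ with $|z_0|_\sigma\leq C\eps$ and $|\Psi(z_0)-(\eta_0,\psi_0)|_{2h,0}\leq\eps^{M/2}$.
\end{lemma}

\begin{proof}
For a symmetric pair $f$, let $\pi f\in\C^{2n}$ be the low coordinates of $\Cc_0f$ in the basis $(e_j)$. Then $|\pi(\eta_0,\psi_0)|_\sigma\leq C_1\eps$. By Lemma \ref{poly} with $\rho=\sigma$, the map
$$
z\mapsto\pi(\eta_0,\psi_0)-\pi(\Psi-\Psi_1)(z)
$$
has Lipschitz constant $\lesssim\eps\Gamma$ on the real ball $|z|_\sigma\leq2C_1\eps$. It is thus a contraction of this ball. At its fixed point $z_0$, the difference $\Psi(z_0)-(\eta_0,\psi_0)$ has only high modes, and its norm in $\Lc_{\sigma,0}$ is $\lesssim\eps$ by Lemma \ref{poly}. Its norm in $\Lc_{2h,0}$ is therefore $\lesssim\eps\Gamma e^{-\sigma N}$, and we conclude with \eqref{param}.
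\end{proof}

Let $z_j^\pm(t)=e^{\mp it\varpi_j(z_0)}z_{0,j}^\pm$ be the orbit of $z_0$ under $\Dc$. It is real and $|z(t)|_\sigma\leq C\eps$. We write $\beta(t)$, $U^a(t)$, and so on, for the values at $z(t)$. \emph{From now on the moving coordinates are given by this $\beta(t)$.} The problem to solve is
\begin{equation}\label{pb}
\partial_tU=F(U),\qquad U(0)=U^{\rm in}:=X(0)^\sharp(\eta_0,\psi_0).
\end{equation}
By \eqref{conj}, \eqref{compo}, \eqref{bounded}, \eqref{schwarz} and Lemma \ref{datum}, for all $t$,
\begin{gather}
|\partial_tU^a-F(U^a)|_{h,0}+|v^a|_{h,1}+|U^{\rm in}-U^a(0)|_{h,0}\leq C\eps^{M/2},\label{err}\\
|(\beta,\partial_t\beta,U^a,\partial_tU^a)|_{h,5}+\|S^a-I\|_{h,2}\leq\eps^{1/2}.\label{small}
\end{gather}

\subsection{Normal form result}

By \eqref{err}, the transport term in \eqref{eqW} is negligible at $U^a$. What remains is the system
$$
i\partial_tW=\Ac(t)W,\qquad\Ac=\Sigma\Lambda^{1/2}S^a\Lambda^{1/2}.
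$$
Since $\Sigma\Ac$ is symmetric, the product $\jp{\Sigma W,W'}$ of two solutions is constant. We use this fact twice, for the high modes and for the low modes. Let $\Pi_0$ be the projection on the low modes of both components. Let $\Pi_+$ and $\Pi_-$ be the projections on the high modes of the first and of the second component.

\begin{proposition}\label{high}
There is a $C^1$ family $P(t)\in\Mc_{0,1}$ such that
$$
\|P-(\Pi_+-\Pi_-)\|_{0,1}\leq C\eps^{1/2},\qquad\|i\partial_tP-[\Ac,P]\|_{H^{1/2}\to L^2}\leq C\eps^{M/2}.
$$
\end{proposition}

\begin{proof}
For a polynomial in $z$ with operator coefficients, let $[\,\cdot\,]_q$ be the largest norm in $\Mc_{0,q}$ of a coefficient. Write $S^a(z)=I+\sum_{m=1}^MS_m+S_{>M}$. By \eqref{bounded} and Cauchy's inequalities, $[S_m]_q\lesssim\Gamma^{3m}$. By \eqref{schwarz}, $\|S_{>M}(z(t))\|_{0,q}\lesssim(\eps\Gamma^3)^{M+1}$.

We construct $\Theta=I+\sum_{m=1}^M\Theta_m$ and $Z=\sum_{m=1}^MZ_m$, with $Z$ commuting with $\Pi_0$ and $\Pi_\pm$, such that
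$$
\Rc:=i\Dc\Theta-\Ac\Theta+\Theta\big(\Sigma\Lambda+\Lambda^{1/2}Z\Lambda^{1/2}\big)=O(|z|^{M+1}).
$$
In degree $m$ this is the homological equation
\begin{equation}\label{homo}
i\Dc_0\Theta_m-[\Sigma\Lambda,\Theta_m]=\Lambda^{1/2}(Q_m-Z_m)\Lambda^{1/2},
\end{equation}
where, with $\Theta_0=I$,
\begin{align*}
Q_m={}&\sum_{p=1}^m\Sigma S_p\Lambda^{1/2}\Theta_{m-p}\Lambda^{-1/2}-\sum_{p=1}^{m-1}\Lambda^{-1/2}\Theta_{m-p}\Lambda^{1/2}Z_p\\
&-\sum_{p=2}^{m-1}\Lambda^{-1/2}(i\Dc_p\Theta_{m-p})\Lambda^{-1/2}.
\end{align*}
We claim that $[\Theta_m]_q\lesssim\Gamma^{4m}$ and $[Z_m]_q\lesssim\Gamma^{4m-1}$ for each $q$. If this holds in lower degrees, then $[Q_m]_q\lesssim\Gamma^{4m-1}$ by \eqref{comm}. We take
$$
Z_m=\Pi_0Q_m\Pi_0+\Pi_+Q_m\Pi_++\Pi_-Q_m\Pi_- ,
$$
and we let the three corresponding blocks of $\Theta_m$ vanish. Any other entry has indices $(j,\iota)$ and $(k,\iota')$, where $\iota,\iota'=\pm1$ label the components. In the coefficient of $z^\alpha$, equation \eqref{homo} asks us to multiply the entry of $Q_m$ by
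\begin{equation}\label{factor}
\frac{(\omega_j\omega_k)^{1/2}}{\Omega(\ell(\alpha))-\iota\omega_j+\iota'\omega_k}.
\end{equation}
Either exactly one of $j,k$ is high, or both are high and $\iota'=-\iota$. In both cases the denominator is some $\Omega(\ell)$ to which Lemma \ref{div} applies, and the larger of $\omega_j,\omega_k$ does not cancel in it. So \eqref{factor} is $\lesssim\Gamma$ in modulus, uniformly in $j$ and $k$. The claim follows.

The remainder $\Rc$ consists of $-\Sigma\Lambda^{1/2}S_{>M}\Lambda^{1/2}\Theta$ and of finitely many products like those in $\Lambda^{1/2}Q_m\Lambda^{1/2}$, of degrees between $M+1$ and $2M$. At $z(t)$ we thus have
$$
\|\Theta-I\|_{0,1}\leq\eps^{1/2},\qquad\|\Lambda^{-1/2}\Rc\Lambda^{-1/2}\|_{0,1}\lesssim(\eps\Gamma^4)^{M+1}.
$$
So $\Theta$ is invertible in $\Mc_{0,1}$, and $\|\Rc\|_{H^{1/2}\to L^2}\leq\eps^{M/2}$ by Lemma \ref{op}. Put $P=\Theta(\Pi_+-\Pi_-)\Theta^{-1}$. Since $\Pi_\pm$ commute with $\Sigma\Lambda+\Lambda^{1/2}Z\Lambda^{1/2}$, we get
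$$
i\partial_tP=[i(\partial_t\Theta)\Theta^{-1},P]=[\Ac,P]+[\Rc\Theta^{-1},P].
$$
The operators $P$ and $\Theta^{-1}$ are bounded on $L^2$ and on $H^{1/2}$, which gives the result.
\end{proof}

The low block has exact resonances, due to the dependence of the frequencies on the actions. They cause at most a linear growth in time.

\begin{proposition}\label{low}
There is a $C^1$ family of linear maps $Y(t):\C^{2n}\to H^1$, $0\leq t\leq T$, such that
$$
\|Y\|_{\C^{2n}\to H^1}\lesssim T,\qquad\|i\partial_tY-\Ac Y\|_{\C^{2n}\to H^{-1/2}}\lesssim T\eps^{M/2},
$$
and such that every symmetric $w\in L^2$ of zero mean satisfies
\begin{equation}\label{lowcontrol}
\|\Pi_0w\|\leq2T\,|Y^*\Sigma w|+\eps^{1/2}\|w\| .
\end{equation}
\end{proposition}

\begin{proof}
Let $Y_1(z)=\Cc_{U^a(z)}X(z)^\sharp\dd\Psi(z)$. It is holomorphic on $\Oc$, and its norm from $\C^{2n}$ to $H^1$ is $\lesssim\Gamma$, by Lemma \ref{poly} with $\rho=2h$ and \eqref{compo}. By \eqref{schwarz},
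\begin{equation}\label{Y1}
\|Y_1(z(t))-Y_1(0)\|_{\C^{2n}\to H^1}\leq\eps^{1/2}.
\end{equation}
The map $Y_1(0)=\Cc_0\Psi_1$ is an $L^2$ isometry onto the symmetric part of the range of $\Pi_0$.

Let $L(t)$ be the differential at $z_0$ of the time $t$ flow of $\Dc$. Since $|z||\dd\varpi_j(z)|\lesssim\eps^2\Gamma$ along the orbit, the explicit formula for the flow gives $\|L(t)\|\leq2T$. The same bound holds for $L(t)^{-1}$, which is the differential of the time $-t$ flow at $z(t)$. We set $Y(t)=Y_1(z(t))L(t)$. The first bound and \eqref{lowcontrol} follow from \eqref{Y1}.

We now differentiate the identity $\partial_t\Psi(z(t))-F_0(\Psi(z(t)))=R(z(t))$ with respect to $z_0$ in a direction $z'$, and afterwards apply $X(t)^\sharp$. By the linearization of \eqref{conj}, the function $\delta=X^\sharp\dd\Psi(z(t))L(t)z'$ solves
$$
\partial_t\delta-\dd F(U^a)\delta=X^\sharp\dd R(z(t))L(t)z' .
$$
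Lemma \ref{lin} then gives
$$
\partial_tY+i\Ac Y=-\Tc_{v^a}Y+\Cc_{U^a}X^\sharp\dd R(z(t))L(t).
$$
The first term on the right is bounded by \eqref{err}. For the second, Cauchy's inequality and \eqref{schwarz} show that $\dd R(z(t))$ has norm $\lesssim\Gamma^3(\eps\Gamma^3)^M\leq(\eps\Gamma^4)^M$ as a map into $\Lc_{2h,1}$.
\end{proof}

We can now solve the linearized equation near $U^a$ in a thin shrinking strip. For $0\leq\lambda\leq1$ and $0\leq t\leq T$ let
$$
\rho_\lambda(t)=T^{-12}(2+\lambda-t/T)\in[T^{-12},3T^{-12}],
$$
and
$$
\|f\|_\lambda=\sup_t|f(t)|_{\rho_\lambda(t),0},\qquad
\tn{\delta}_\lambda=\sup_t\big(|\delta(t)|_{\rho_\lambda(t),5}+|\partial_t\delta(t)|_{\rho_\lambda(t),5}\big).
$$
The Fourier coefficients are understood to be continuous in time for the first norm, and $C^1$ for the second. The functions are then continuous, respectively $C^1$, with values in every $\Lc_{0,q}$.

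\begin{theorem}\label{linear}
Let $b=12(d+10)+7$. For $\eps$ small enough, the following holds for all $0\leq\lambda'<\lambda\leq1$. Let $U$, $f$ and $\delta^0$ be real and symmetric, with $\tn{U-U^a}_\lambda\leq T^{-19}$. Then the problem
$$
\partial_t\delta-\dd F(U)\delta=f,\qquad\delta(0)=\delta^0
$$
has a real symmetric solution on $[0,T]$ with
$$
\tn{\delta}_{\lambda'}\leq\Big(\frac{T}{\lambda-\lambda'}\Big)^b\theta,\qquad\theta:=\|f\|_\lambda+|\delta^0|_{\rho_\lambda(0),0}.
$$
\end{theorem}

\begin{proof}
Let $\rho(t)=\rho_{(\lambda+\lambda')/2}(t)\leq h$ and $\kappa=T^{12}/(\lambda-\lambda')$. Let $v$ and $S$ be the coefficients \eqref{coef} at $U$. By Proposition \ref{hol} and \eqref{small}, they are Lipschitz functions of $(U,\partial_tU)\in\Lc_{\rho,5}$ with values in $\Lc_{\rho,1}$ and $\Mc_{\rho,1}$. Since $\eps^{M/2}\leq T^{-25}$, estimate \eqref{err} gives
$$
|v|_{\rho,1}+\|S-S^a\|_{\rho,1}\leq CT^{-19}.
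$$
By Lemma \ref{lin}, the equation for $w=e^{\rho(t)|D|}\Cc_U\delta$ is
\begin{equation}\label{parab}
\partial_tw=-i\Ac w-T^{-13}|D|w+\Bc_1w+\Bc_2w+g,
\end{equation}
where $g=e^{\rho|D|}\Cc_Uf$ and
$$
\Bc_1=-i\Sigma\Lambda^{1/2}\big((S^a)^\rho-S^a\big)\Lambda^{1/2},\qquad
\Bc_2=-i\Sigma\Lambda^{1/2}(S-S^a)^\rho\Lambda^{1/2}-\Tc_v^\rho .
$$
From Lemmas \ref{op} and \ref{lin}, \eqref{small} and \eqref{loss} we get
\begin{equation}\label{B12}
\begin{gathered}
\|\Bc_1\|_{H^{1/2}\to L^2}\leq CT^{-12},\qquad\|\Bc_2\|_{H^{1/2}\to H^{-1/2}}\leq CT^{-19},\\
\|w(0)\|+\sup_t\|g\|\leq C\kappa\theta .
\end{gathered}
\end{equation}

\emph{Existence.} We use Lions' theorem \cite[Chapter 3]{LM}. Let $A(t):H^{1/2}\to H^{-1/2}$ be weakly measurable and uniformly bounded, with $\re\jp{Aw,w}\geq c\|w\|_{H^{1/2}}^2-c'\|w\|^2$ for some $c,c'>0$. Then $\partial_tw+Aw=g\in L^2(0,T;H^{-1/2})$ has, for each datum in $L^2$, a unique solution in $L^2(0,T;H^{1/2})\cap H^1(0,T;H^{-1/2})$, and this solution is continuous in $L^2$.

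This applies to \eqref{parab}, because $\Ac$ and $\Bc_1$ are bounded from $H^{1/2}$ to $L^2$ and $CT^{-19}<T^{-13}/2$. By uniqueness, $w$ is symmetric and its two components are conjugate.

\emph{Energy estimate.} We define
$$
E(t)=\re\jp{\Sigma Pw,w}+8T^2|Y^*\Sigma w|^2=\jp{\Ec(t)w,w},
$$
with $\Ec$ self-adjoint. By Propositions \ref{high} and \ref{low}, we have $\Ec=I-\Pi_0+\Ec'+\Ec''$. Here $\Ec'$ has norm at most $C\eps^{1/2}$ on $H^p$ for $|p|\leq1$, and $\Ec''=8T^2\Sigma YY^*\Sigma$ has norm at most $T^5$ from $H^{-1}$ to $H^1$. Together with \eqref{lowcontrol}, this gives
\begin{equation}\label{coerc}
\tfrac12\|w\|^2\leq E\leq CT^5\|w\|^2 .
\end{equation}
The operator $\Ec$ is $C^1$ in time on $H^{\pm1/2}$, so $E$ is absolutely continuous. Since $\Sigma\Ac$ is symmetric,
\begin{align*}
\partial_tE={}&\re\jp{\Sigma(\partial_tP+i[\Ac,P])w,w}+16T^2\re\jp{(\partial_tY+i\Ac Y)^*\Sigma w,Y^*\Sigma w}\\
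&+2\re\jp{-T^{-13}|D|w+\Bc_1w+\Bc_2w+g,\Ec w}.
\end{align*}
By the same two propositions, the first line is at most $CT^5\eps^{M/2}\|w\|_{H^{1/2}}^2\leq CT^{-20}\|w\|_{H^{1/2}}^2$. For the second line, the decomposition of $\Ec$ and \eqref{B12} give
\begin{align*}
-2T^{-13}\re\jp{|D|w,\Ec w}&\leq-T^{-13}\|w\|_{H^{1/2}}^2+CT^{-8}\|w\|^2,\\
2|\jp{\Bc_1w,\Ec w}|&\leq CT^{-7}\|w\|_{H^{1/2}}\|w\|\leq\tfrac12T^{-13}\|w\|_{H^{1/2}}^2+CT^{-1}\|w\|^2,\\
2|\jp{\Bc_2w,\Ec w}|&\leq CT^{-14}\|w\|_{H^{1/2}}^2,\\
2|\jp{g,\Ec w}|&\leq T^{-1}\|w\|^2+CT^{11}\|g\|^2 .
\end{align*}
The total coefficient of $\|w\|_{H^{1/2}}^2$ is negative. Hence $\partial_tE\leq CT^{-1}E+CT^{11}\|g\|^2$. Gronwall's lemma, \eqref{B12} and \eqref{coerc} yield
$$
\sup_{0\leq t\leq T}\|w(t)\|\leq CT^6\kappa\theta .
$$

\emph{Return to $\delta$.} We set $\delta=\Cc_U^{-1}e^{-\rho|D|}w$. Bounding $(\zeta,\varphi)$, and then $\delta$, in an $\ell^1$ norm costs at most $d+1$ derivatives. Bounding $\partial_t\delta=\dd F(U)\delta+f$ costs three more, and the norm $\tn{\cdot}$ requires five more. We pay for these in three steps by \eqref{loss}, reducing the parameter from $(\lambda+\lambda')/2$ to $\lambda'$. Each derivative costs a factor $C\kappa$. Thus $\tn{\delta}_{\lambda'}\leq CT^6\kappa^{d+10}\theta$, which gives the result.
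\end{proof}

\subsection{Newton argument}

We can now prove Theorem \ref{main}. Let $s'=s+d+2$ and
\begin{equation}\label{choiceM}
M=2r(3b+12s'+4).
\end{equation}
Then $M\geq50r$, and $10M\leq C_d\,rs$ for a constant $C_d$ depending only on $d$. This defines $C_d$, and the hypothesis on $\sigma$ implies $\sigma\geq10Mh$.

We solve \eqref{pb} by iteration, starting from $U^{(0)}=U^a$. Let $\lambda_k=2^{-k}$ and $f^{(k)}=\partial_tU^{(k)}-F(U^{(k)})$. We set $U^{(k+1)}=U^{(k)}+\delta^{(k)}$, where
$$
\partial_t\delta^{(k)}-\dd F(U^{(k)})\delta^{(k)}=-f^{(k)},\qquad\delta^{(k)}(0)=U^{\rm in}-U^{(k)}(0).
$$
The initial value vanishes for $k\geq1$. Let $\theta_k=\|f^{(k)}\|_{\lambda_k}+|\delta^{(k)}(0)|_{\rho_{\lambda_k}(0),0}$. As long as $\tn{U^{(k)}-U^a}_{\lambda_k}\leq T^{-19}$, Theorem \ref{linear} provides $\delta^{(k)}$ with
$$
\tn{\delta^{(k)}}_{\lambda_{k+1}}\leq(2^{k+1}T)^b\theta_k\leq x_k:=(2^{k+2}T)^{3b}\theta_k .
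$$
The new error is
$$
f^{(k+1)}=F(U^{(k)})+\dd F(U^{(k)})\delta^{(k)}-F(U^{(k)}+\delta^{(k)}).
$$
If $x_k\leq T^{-19}$, Proposition \ref{hol} gives
$$
\theta_{k+1}\leq C\tn{\delta^{(k)}}_{\lambda_{k+1}}^2\leq(2^{k+1}T)^{3b}\theta_k^2,\qquad\text{that is,}\qquad x_{k+1}\leq x_k^2 .
$$
By \eqref{err} and \eqref{choiceM}, we have $x_0\leq\frac12T^{-12s'-3}$. By induction $x_k\leq x_0^{2^k}$ and $\tn{U^{(k)}-U^a}_{\lambda_k}\leq2x_0\leq T^{-19}$, so the iteration never stops. It converges for the norm $\tn{\cdot}_0$ to a real symmetric solution $U$ of \eqref{pb} on $[0,T]$, with $\tn{U-U^a}_0\leq T^{-12s'-3}$. Since $\rho_0(t)\geq T^{-12}$, estimate \eqref{loss} gives
$$
|U(t)-U^a(t)|_{0,s'}\leq CT^{-3}\leq C\eps^3 .
$$

By \eqref{small}, $X(t)$ is an analytic diffeomorphism of $\T$, and $(X^\sharp)^{-1}$ is bounded on $C^{s'}(\T)$ uniformly in $t$ and $\eps$. By \eqref{conj}, the pair $(\eta,\psi)=(X^\sharp)^{-1}U$ solves \eqref{ww} with datum $(\eta_0,\psi_0)$, and it is analytic in $x$. Since $C^{s'}\subset\Lc_{0,s+1}$, it differs from $\Psi(z(t))$ by $O(\eps^3)$ in $\Lc_{0,s+1}$. Lemma \ref{poly} and Proposition \ref{approx}(iii) then yield
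$$
|(\eta,\psi)(t)-\Psi_1(z(t))|_{0,s+1}\lesssim\eps^2\Gamma=\eps^{19/10}.
$$
As $|\Psi_1(z(t))|_{0,s+1}\leq C|z(t)|_\sigma\leq C\eps$, this proves \eqref{est1}. It also shows that
$$
\Big|u(t)-\sum_jz_j^+(t)e_j\Big|_{0,s}\leq\tfrac12\eps^{3/2}.
$$
The moduli $|z_j^+(t)|$ are constant and the $e_j$ have disjoint spectra, so \eqref{est2} follows. \qed

\appendix
\section{Proof of the non resonance condition}

The use of the depth as a parameter, through lower bounds on derivatives in $h$, comes from \cite{BBHM}. There the excited modes form a fixed finite set. Here their number grows, and we need the exact rate at which the divisors degenerate.

Fix $M$ and a compact interval $I\subset(0,\infty)$. Constants depend only on $M$, $I$ and $\T$. Let $0<|\ell|_1\leq M$. Let $\mu_1<\dots<\mu_m$ be the lengths of the modes in the support of $\ell$, and let $\ell_1,\dots,\ell_m$ be the corresponding entries. We study
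$$
f(h)=\Omega(\ell)=\sum_{i=1}^m\ell_i\sqrt{\mu_i\tanh(\mu_ih)} .
$$
With $y=e^{-2x}$ we have $\sqrt{\tanh x}=(1-y)(1-y^2)^{-1/2}=\sum_{n\geq0}c_ny^n$, where $c_1=-1$ and $|c_n|\leq1$. Thus
\begin{equation}\label{series}
f'(h)=-2\sum_{i=1}^m\sum_{n\geq1}\ell_i\,n\,c_n\,\mu_i^{3/2}e^{-2n\mu_ih}.
\end{equation}
Since $\mu_1$ is bounded from below, we have for $h\in I$, $p\geq0$ and $n_0\in\{1,2\}$
\begin{equation}\label{tails}
\sum_{n\geq n_0}(n\mu_i)^pe^{-2n\mu_ih}\leq C_p\mu_i^pe^{-2n_0\mu_ih}\leq C'_p\jp{\mu_1}^pe^{-2n_0\mu_1h}.
\end{equation}
In particular
\begin{equation}\label{upper}
|f^{(p)}(h)|\leq C_p\jp{\mu_1}^{p+1}e^{-2\mu_1h}\qquad\text{for }p\geq1,\ h\in I .
\end{equation}

\begin{lemma}\label{transv}
Let $\nu_1=M(\tau+1)$. There are $p_*\geq1$ and $c>0$, independent of $\ell$, such that
$$
\max_{1\leq p\leq p_*}|f^{(p)}(h)|\geq c\,\jp{\mu_1}^{-\nu_1}e^{-2\mu_1h}\qquad\text{for all }h\in I .
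$$
\end{lemma}

\begin{proof}
Consider the differential operator of order $m-1$
$$
\mathcal Q=\prod_{i=2}^m\frac{\partial_h+2\mu_i}{2(\mu_i-\mu_1)} .
$$
By \eqref{dioph}, both $1/(\mu_i-\mu_1)$ and $\mu_i/(\mu_i-\mu_1)=1+\mu_1/(\mu_i-\mu_1)$ are $O(\jp{\mu_1}^{\tau+1})$. So the coefficients of $\mathcal Q$ are $O(\jp{\mu_1}^{\nu_1})$. This operator fixes $e^{-2\mu_1h}$ and annihilates $e^{-2\mu_ih}$ for $i\geq2$. By \eqref{series} and \eqref{tails},
$$
\mathcal Qf'(h)=2\ell_1\mu_1^{3/2}e^{-2\mu_1h}+O\big(\jp{\mu_1}^{\nu_1+M+1}e^{-4\mu_1h}\big).
$$
This proves the lemma, with $p_*=M$, when $\mu_1$ exceeds some constant $\mu_*$.

Suppose that the lemma fails among the $\ell$ with $\mu_1\leq\mu_*$. Then there are functions $f_q$ of this kind and points $h_q\in I$ such that $|f_q^{(p)}(h_q)|\leq1/q$ for $1\leq p\leq q$. After extraction, $h_q\to h_\infty$, and $m$ and the $\ell_i$ are constant. We may also assume that $\mu_1,\dots,\mu_{m'}$ are constant for some $m'\geq1$, and that the other $\mu_i$ tend to infinity.

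The derivatives of the terms with $i>m'$ tend to $0$ uniformly on $I$. So all the derivatives of the sum $f_\infty$ of the first $m'$ terms vanish at $h_\infty$. Being analytic on $(0,\infty)$, the function $f_\infty$ is constant. But \eqref{series} gives $e^{2\mu_1h}f_\infty'(h)\to2\ell_1\mu_1^{3/2}\neq0$ as $h\to\infty$, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{nonres}]
We use the classical sublevel estimate (see \cite{CCW}): if $|f^{(p)}|\geq A>0$ on an interval, with $p\geq1$, then the subset where $|f|\leq\theta A$ has measure at most $C_p\theta^{1/p}$.

Let $\nu_2=\nu_1+p_*+2$. We cut $I$ into $O(\jp{\mu_1}^{\nu_2})$ intervals of length at most $c'\jp{\mu_1}^{-\nu_2}$, with $c'$ small. Consider one of them, with left end $h_*$. By Lemma \ref{transv} and \eqref{upper}, there is $1\leq p\leq p_*$ such that $|f^{(p)}|\geq\frac c2\jp{\mu_1}^{-\nu_1}e^{-2\mu_1h_*}$ on the whole interval. Summing over the intervals, we get for $0<\theta\leq1$
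$$
\operatorname{meas}\big\{h\in I:\ |f(h)|\leq\theta\jp{\mu_1}^{-\nu_1}e^{-2\mu_1h}\big\}\leq C\jp{\mu_1}^{\nu_2}\theta^{1/p_*}.
$$
We choose $\theta=\jp{\mu_m}^{-p_*(\nu_2+dM+2)}$. The number of $\ell$ with $\jp{\mu_m}\leq K$ is $O(K^{dM})$, so these measures have a finite sum.

By the Borel--Cantelli lemma, for almost every $h\in I$ the required bound holds, with $\nu=\nu_1+p_*(\nu_2+dM+2)$, for all but finitely many $\ell$. Each $f$ is analytic and non constant, so for almost every $h$ none of them vanishes. The finitely many exceptions are then absorbed in the constant $c$. We conclude by letting $M$ run over the integers and $I$ over a countable family of intervals covering $(0,\infty)$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ABZ16} T. Alazard, N. Burq and C. Zuily, \emph{Cauchy theory for the gravity water waves system with non-localized initial data}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 33 (2016).

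\bibitem{ABZ22} T. Alazard, N. Burq and C. Zuily, \emph{Cauchy theory for the water waves system in an analytic framework}, Tokyo J. Math. 45 (2022).

\bibitem{BBHM} P. Baldi, M. Berti, E. Haus and R. Montalto, \emph{Time quasi-periodic gravity water waves in finite depth}, Invent. Math. 214 (2018).

\bibitem{Ber} M. Berti, \emph{Long time dynamics of space periodic water waves}, arXiv:2512.22115.

\bibitem{BD} M. Berti and J.-M. Delort, \emph{Almost global solutions of capillary-gravity water waves equations on the circle}, Lecture Notes of the Unione Matematica Italiana 24, Springer, 2018.

\bibitem{BFP} M. Berti, R. Feola and F. Pusateri, \emph{Birkhoff normal form and long time existence for periodic gravity water waves}, Comm. Pure Appl. Math. 76 (2023).

\bibitem{BMM} M. Berti, A. Maspero and F. Murgante, \emph{Hamiltonian Birkhoff normal form for gravity-capillary water waves with constant vorticity: almost global existence}, Ann. PDE 10 (2024).

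\bibitem{CCW} A. Carbery, M. Christ and J. Wright, \emph{Multidimensional van der Corput and sublevel set estimates}, J. Amer. Math. Soc. 12 (1999).

\bibitem{FG} E. Faou and B. Gr\'ebert, \emph{A Nekhoroshev-type theorem for the nonlinear Schr\"odinger equation on the torus}, Anal. PDE 6 (2013); arXiv:1003.4845.

\bibitem{FMM} R. Feola, R. Montalto and F. Murgante, \emph{Quasi-resonant normal form and quadratic lifespan for 3D gravity-capillary water waves}, arXiv:2604.20968.

\bibitem{HIT} B. Harrop-Griffiths, M. Ifrim and D. Tataru, \emph{Finite depth gravity water waves in holomorphic coordinates}, Ann. PDE 3 (2017).

\bibitem{HXC} B. He, H. Xiao and J. Cao, \emph{Quartic frequency shifts and polynomial lifespans for periodic deep-water gravity waves}, arXiv:2612.43530.

\bibitem{IP} A. Ionescu and F. Pusateri, \emph{Long-time existence for multi-dimensional periodic water waves}, Geom. Funct. Anal. 29 (2019).

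\bibitem{LMMT} B. Langella, A. Maspero, F. Murgante and S. Terracina, \emph{Transfer of energy for pure-gravity water waves with constant vorticity}, arXiv:2604.08343.

\bibitem{Lan} D. Lannes, \emph{The water waves problem: mathematical analysis and asymptotics}, Mathematical Surveys and Monographs 188, AMS, 2013.

\bibitem{LM} J.-L. Lions and E. Magenes, \emph{Non-homogeneous boundary value problems and applications}, Vol. I, Springer, 1972.

\bibitem{LGJV} R. de la Llave, A. Gonz\'alez, \`A. Jorba and J. Villanueva, \emph{KAM theory without action-angle variables}, Nonlinearity 18 (2005).

\bibitem{Nir} L. Nirenberg, \emph{An abstract form of the nonlinear Cauchy--Kowalewski theorem}, J. Differential Geom. 6 (1972).

\bibitem{PT} P. Plotnikov and J. Toland, \emph{Nash--Moser theory for standing water waves}, Arch. Ration. Mech. Anal. 159 (2001).

\bibitem{Wu} S. Wu, \emph{The quartic integrability and long time existence of steep water waves in 2D}, arXiv:2010.09117.

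\bibitem{Zh} F. Zheng, \emph{Long-term regularity of 3D gravity water waves}, Comm. Pure Appl. Math. 75 (2022); arXiv:1910.01912.

\end{thebibliography}
\end{document}
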